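# Distributed Minimum Cut in $\widetilde O(\lambda D)$ Rounds

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the exact minimum cut problem in the CONGEST model, on $n$-vertex networks with diameter $D$ and edge connectivity $\lambda$. The known algorithms take either $\widetilde O(D+\sqrt n)$ rounds [Dory et al., STOC '21] or $(\lambda D)^{O(\lambda)}$ rounds [Parter, DISC '19]. Near-diameter time has been known only for $\lambda\le 2$ [Pritchard, Thurimella, TALG '11]. Daga et al. [STOC '19] asked whether $\mathrm{poly}(\lambda,D,\log n)$ rounds suffice. We answer this question with a bound that is linear in both $\lambda$ and $D$, up to polylogarithmic factors:

- A minimum cut can be found in $\widetilde O(\lambda D)$ rounds with high probability. This is $\widetilde O(D)$ for every polylogarithmic $\lambda$, and it matches the lower bound of [Ghaffari, Kuhn, DISC '13].
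- In a graph with polynomially bounded integer weights, given $k$, a minimum cut can be found in $\widetilde O(kD)$ rounds whenever some minimum cut has at most $k$ edges.

We use the linear edge labels that underlie the fault-tolerant connectivity schemes of [Dory, Parter, PODC '21]. Our main tool computes such labels quickly on a connected spanning subgraph of arbitrary diameter, after a sparse random set of edges is added to it.

## 1 Introduction

The edge connectivity $\lambda$ of a network is the least number of link failures that can disconnect it. We consider how fast a network can compute this number, and a cut attaining it, when each link carries $O(\log n)$ bits per round. This is the CONGEST model. Throughout, $\widetilde O$ and $\widetilde\Omega$ suppress factors polylogarithmic in $n$.

In terms of $n$ and the diameter $D$, the problem is well understood. A sequence of works [GK13, NS14, DHNS19, GNT20] led to the exact $\widetilde O(D+\sqrt n)$-round algorithm of Dory, Efron, Mukhopadhyay and Nanongkai [DEMN21], which is optimal for weighted graphs [DHK+12]. However, the hard instances of small diameter have large minimum cuts. They do not show that $\sqrt n$ rounds are needed to discover that a few failures can disconnect the network.

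**Small Cuts.** Pritchard and Thurimella [PT11] found cuts of one or two edges in $O(D)$ rounds, using cycle space sampling. Daga, Henzinger, Nanongkai and Saranurak [DHNS19] asked for an extension to larger cuts.

**Question 1.1.** *Can one decide in $\mathrm{poly}(k,D,\log n)$ rounds whether the edge connectivity is at most $k$?*

Parter [Par19] settled the case of constant $k$ with a $(kD)^{O(k)}$-round algorithm, and Daga [Dag20] gave an $O(D^2)$-round algorithm for $k=3$. To the best of our knowledge, no bound polynomial in all three parameters was known.

**The Optimal Round Complexity.** Ghaffari and Kuhn [GK13] proved a lower bound of $\widetilde\Omega(\sqrt{n/\lambda})$ rounds on simple unweighted graphs of diameter $\widetilde O(\lambda^{-1}\sqrt{n/\lambda})$. As observed in [Par19], this is a bound of $\widetilde\Omega(\lambda D)$. It leaves a polynomial gap already at $\lambda=3$, since $\widetilde O(D)$-round algorithms are known only for cuts of at most two edges (see the discussion in [PP22]).

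**Question 1.2.** *Can cuts of every constant size be found in $\widetilde O(D)$ rounds? More generally, is the $\widetilde\Omega(\lambda D)$ bound tight?*

### 1.1 Our Results

We answer both questions affirmatively. Our algorithms are randomized, and "w.h.p." means with probability at least $1-n^{-c}$ for any desired constant $c$. We allow positive integer weights bounded by $\mathrm{poly}(n)$. Then $\lambda$ is the weight of a minimum cut, and $D$ is still the unweighted diameter.

**Theorem 1.3 (Minimum Cut).** *There is a CONGEST algorithm that, w.h.p., computes a minimum cut in $\widetilde O(\lambda D)$ rounds. It needs no prior knowledge of $\lambda$. Every vertex learns $\lambda$ and its own side of the cut.*

This is tight up to polylogarithmic factors on the networks of [GK13]. Together with [DEMN21] it gives $\widetilde O(\min\{\lambda D,\,D+\sqrt n\})$ rounds. Table 1 lists the earlier bounds.

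| Reference | Cut value | Rounds |
|---|---|---|
| Pritchard and Thurimella [PT11] | $\lambda\le 2$ | $O(D)$ |
| Daga [Dag20] | $\lambda\le 3$ | $O(D^2)$ |
| Nanongkai and Su [NS14] | any | $\widetilde O(\lambda^4(D+\sqrt n))$ |
| Parter [Par19] | any | $(\lambda D)^{O(\lambda)}$ |
| Dory et al. [DEMN21] | any | $\widetilde O(D+\sqrt n)$ |
| **Here** | any | $\widetilde O(\lambda D)$ |

*Table 1: Exact minimum cut algorithms in the CONGEST model.*

Theorem 1.3 follows from a stronger statement, in which only the number of edges in the cut matters.

**Theorem 1.4 (Minimum Cuts with Few Edges).** *Given an integer $1\le k\le\mathrm{poly}(n)$, one can compute a cut and its weight in $\widetilde O(kD)$ rounds. If some minimum cut has at most $k$ edges, then w.h.p. the output is a minimum cut.*

Our main tool is a labeling algorithm whose running time does not depend on the diameter of the subgraph being labeled.

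**Theorem 1.5 (Labels for a Perturbed Subgraph, Informal).** *Let $A$ be a connected spanning subgraph and let $p\in(0,1]$. In $\widetilde O(D/p)$ rounds one can compute, with constant probability, cycle space labels for $A\cup H$. Here $H$ is a random set that contains each edge with probability at most $p$.*

**Open Problems.** We do not know a deterministic $\mathrm{poly}(\lambda,D,\log n)$-round algorithm. Our use of tree packing is specific to global edge cuts, so the corresponding questions for $s$-$t$ cuts and for vertex cuts are not resolved here.

### 1.2 Our Techniques

**Linear Labels.** Dory and Parter [DP21] decide connectivity under edge faults from short labels of the faulty edges. Both of their schemes rest on linearity. In the first, which uses cycle space sampling [PT11], the labels of an edge set XOR to zero when the set is a cut. In the second, which uses graph sketches [AGM12], the XOR of the labels of the *tree* edges in a cut is a sketch of the *whole* cut.

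These labels let us examine a given edge set. To search for an unknown cut, we must bring the relevant labels to one vertex, and with a BFS tree there may be $\lambda$ of them. We therefore place both kinds of labels on a connected subgraph $J$ that crosses a minimum cut at most twice. Then only two labels have to meet. Tree packing [Kar00] provides such subgraphs, but they may have very large diameter. Even testing whether a given subgraph is connected requires $\widetilde\Omega(\sqrt n)$ rounds [DHK+12].

**Adding Random Edges.** If the minimum cut has $k$ edges, a random edge set $H$ of density $p\ll 1/k$ is likely to miss it. So we may add $H$ to any subgraph $A$ that we work with. We show that this removes the $\sqrt n$ barrier.

Let $T$ be a BFS tree and suppose that $A$ is connected. Once a $p$-fraction of $T$ is added to $A$, most edges of $T$ have their endpoints at distance $\widetilde O(1/p)$ in the resulting graph. We find most of these edges with a low-diameter decomposition, contract them, and repeat $O(\log n)$ times.

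It is essential that we contract *only edges of $T$*. The contracted nodes are then subtrees of $T$ and have depth at most $D$, so the cost of simulating them does not grow from phase to phase. Running the phases backwards moves any flow over $\mathbb F_2$ from $T$ to $A\cup H$. Both kinds of labels are obtained from such flows.

**Bringing Two Labels Together.** The two-edge cuts of $J$ form cyclic structures, which we call rings. We repeatedly reduce the number of candidate edges by a constant factor, using two rules. A candidate on a short cycle can be compared with all its possible partners, since they lie on that cycle. Two consecutive candidates on a ring can be merged into one. A merged candidate may represent many edges, but $\widetilde O(k)$ bits suffice to find its best cut with any future partner.

### 1.3 Additional Related Work

**Fault-Tolerant Labels.** Deterministic versions of the schemes of [DP21] appear in [IEWM23, LPS26]. As in [IEWM23], we use syndromes of a Reed–Solomon code as sketches. Parter and Petruschka [PP22] used sketches on a BFS tree to find vertex cuts of size at most two in $\widetilde O(D)$ rounds.

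**Shortcuts.** Low-congestion shortcuts [GH16] avoid the $\sqrt n$ term on favorable topologies, and Ghaffari and Zuzic [GZ22] used them for exact minimum cut. The best shortcut quality can be $\widetilde\Omega(\sqrt n)$ even when $\lambda=O(1)$ and $D=O(\log n)$, so these results do not imply ours.

**Sampling and Contraction.** The fact that random contractions tend to preserve a small cut is due to Karger [Kar93]. Ghaffari and Kuhn [GK13] exposed a random sample in $O(\log n)$ layers, as we do. Our Claim 3.2 combines the sampling argument of Karger, Klein and Tarjan [KKT95] with the greedy spanner [ADD+93]. A related link between sampling and short detours appears in [KP12]. The packing analysis in Section 4 is the usual multiplicative weights argument [PST95, Kar00]. The merging rule in Section 5 is modeled on parallel tree contraction [MR85].

## 2 Preliminaries

Let $G=(V,E,w)$ be a connected graph with $n\ge 2$ vertices, each with a unique identifier of one *word*, that is, $O(\log n)$ bits. We fix a BFS tree $T$. Using $T$, all vertices learn $n$ and a 2-approximation of $D$ in $O(D)$ rounds.

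Subgraphs are spanning and are identified with their edge sets. An edge set is given by telling each vertex which of its incident edges belong to it. The actions of an edge are performed by its endpoints. We write $\mathrm{cc}(A)$ for the number of components of $(V,A)$.

For $X\subseteq V$, let $\delta(X)$ be the set of edges between $X$ and $V\setminus X$, and let $\delta_A(X)=\delta(X)\cap A$. For $X\neq\emptyset,V$, we call $\delta_A(X)$ a *cut of $A$*. The symbol $\oplus$ denotes both XOR and symmetric difference, so $\delta(X\oplus Y)=\delta(X)\oplus\delta(Y)$. It follows that if $A$ is connected, then $\delta_A(X)$ determines $\delta(X)$.

For $y\in\mathbb F_2^E$, define $\partial y\in\mathbb F_2^V$ by $\partial y(v)=\bigoplus_{e\ni v}y(e)$. Then
$$\bigoplus_{v\in X}\partial y(v)=\bigoplus_{e\in\delta(X)}y(e).\tag{1}$$
A vector $y$ with $\partial y=0$ is a *circulation*. A nonempty set $F\subseteq A$ is a cut of $A$ if and only if $\bigoplus_{e\in F}y(e)=0$ for every circulation $y$ supported on $A$ (see [PT11]).

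**Low-Diameter Decompositions.** We use the random shift algorithm of [MPX13], in the version of [FGV21].

**Fact 2.1.** *Let $\Gamma$ be an unweighted multigraph on at most $n$ nodes, and let $1/\mathrm{poly}(n)\le\beta\le 1$. There is a randomized partition of the nodes into groups, each spanned by a rooted tree in $\Gamma$ of depth $O(\beta^{-1}\log n)$, such that each edge joins different groups with probability at most $\beta$. It is computed in $O(\beta^{-1}\log n)$ steps. In each step, every node sends one common word to its neighbors and uses only the minimum word that it receives.*

A *clustering of depth $d$* is a partition $\mathcal P$ of $V$ into clusters, each of which is the vertex set of a rooted tree in $G$ of depth at most $d$, where $d\ge1$. Let $A/\mathcal P$ be the multigraph obtained from $(V,A)$ by contracting each cluster.

One step of Fact 2.1 on $A/\mathcal P$ takes $O(d)$ rounds, by a broadcast and a convergecast in each cluster. The resulting groups form a clustering of depth $O(d\beta^{-1}\log n)$. Its trees consist of the old trees and edges of $A$.

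**Cut Sampling.**

**Fact 2.2 ([Kar99]).** *Consider an unweighted $n$-vertex multigraph with edge connectivity $\lambda$. Keep each edge independently with probability $\rho\ge\min\{1,c\log n/\lambda\}$, for a large enough constant $c$. W.h.p., every cut keeps between $\frac89\rho$ and $\frac{10}9\rho$ times its original number of edges.*

The proofs of a few elementary statements appear in Appendix A.

## 3 Connectivity Labels for a Perturbed Subgraph

Throughout this section, $1/\mathrm{poly}(n)\le p\le 1$. Given an edge set $A$, call a cluster $X$ *open* if $\delta_A(X)\neq\emptyset$, and *closed* otherwise. We first prove the following theorem, and then use its construction to compute labels.

**Theorem 3.1.** *Given any $A\subseteq E$, one can compute in $\widetilde O(D/p)$ rounds a set $H\subseteq T$ and a clustering of depth $\widetilde O(D/p)$ such that:*

- *(a) each edge belongs to $H$ with probability at most $p$;*
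- *(b) each cluster is contained in a component of $A\cup H$;*
- *(c) the expected number of open clusters is at most $\mathrm{cc}(A)/100$.*

### 3.1 The Clustering Algorithm

Set
$$r=\lceil\log_2 n\rceil,\qquad q=p/r,\qquad b=\lceil 16/q\rceil,\qquad h=2r.$$
We construct edge sets $\emptyset=T_0\subseteq T_1\subseteq\dots\subseteq T_r\subseteq T$. The components of $T_i$ are called *fragments*. They are subtrees of $T$, so they form a clustering $\mathcal P_i$ of depth $D$. Their number is $N_i=1+|T\setminus T_i|$.

Phase $i\in\{1,\dots,r\}$ has three steps.

1. Put each edge of $T$ in $H_i$ independently with probability $q$.
2. Apply Fact 2.1 to $\Gamma_i=(A\cup H_i)/\mathcal P_{i-1}$ with $\beta=1/(64bh)$. Let $F_i\subseteq T_{i-1}\cup A\cup H_i$ be the forest whose trees span the groups.
3. Let $T_i$ be the set of edges of $T$ with both endpoints in the same group.

After phase $r$, apply Fact 2.1 to $A/\mathcal P_r$ with $\beta=q/1000$. These groups are the output clusters, and $F_{r+1}\subseteq T_r\cup A$ denotes their forest. The output edge set is $H=\bigcup_i H_i$.

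**Analysis.** We first show that most tree edges have short detours.

**Claim 3.2.** *Condition on $T_{i-1}$. The expected number of edges of $T$ whose endpoints lie in fragments at distance more than $8bh$ in $\Gamma_i$ is at most $2\,\mathrm{cc}(A)/q+N_{i-1}/8$.*

*Proof.* The graph $A/\mathcal P_{i-1}$ has at most $\mathrm{cc}(A)$ components. Choose in it a maximal set of *centers* with pairwise distances greater than $2b$. In a component with at least two centers, the balls of radius $b$ around the centers are disjoint, and each has more than $b$ nodes. So the number of centers is
$$P\le \mathrm{cc}(A)+N_{i-1}/b.$$
Assign each node to a center within distance $2b$. This gives $P$ *parts*, and two nodes of the same part are at distance at most $4b$. The parts do not depend on $H_i$.

For the analysis, build a graph $\Sigma$ on the parts, starting with no edges. Scan the edges of $T$ in a fixed order. Call the current edge *far* if the parts of its endpoints are at distance more than $h$ in the current $\Sigma$. If it is far and belongs to $H_i$, add it to $\Sigma$.

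The graph $\Sigma$ never has a cycle of length at most $h$. Hence it has fewer than $2P$ edges (Lemma A.1). Whether an edge is far depends only on the coins of earlier edges. Therefore
$$q\cdot\mathbb E[\#\text{far edges}]=\mathbb E|E(\Sigma)|\le 2P,$$
and the expected number of far edges is at most $2P/q\le 2\,\mathrm{cc}(A)/q+N_{i-1}/8$.

If an edge is not far, the parts of its endpoints are joined by a path of at most $h$ edges of $H_i$. The fragments of its endpoints are then at distance at most $h+4b(h+1)\le 8bh$ in $\Gamma_i$. ∎

**Claim 3.3.** $\mathbb E[N_r]\le 5\,\mathrm{cc}(A)/q$.

*Proof.* Two fragments at distance at most $8bh$ in $\Gamma_i$ are put in different groups with probability at most $1/8$, by a union bound along a shortest path. There are $N_{i-1}-1$ edges in $T\setminus T_{i-1}$. By Claim 3.2,
$$\mathbb E[N_i\mid T_{i-1}]\le 1+\frac{N_{i-1}}8+\frac{2\,\mathrm{cc}(A)}q+\frac{N_{i-1}}8\le\frac{N_{i-1}}4+\frac{3\,\mathrm{cc}(A)}q.$$
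Since $N_0=n$, we get $\mathbb E[N_r]\le n4^{-r}+4\,\mathrm{cc}(A)/q\le 5\,\mathrm{cc}(A)/q$. ∎

*Proof of Theorem 3.1.* We apply Fact 2.1 a total of $r+1$ times, always to a clustering of depth $D$ and with $1/\beta=\widetilde O(1/p)$. This bounds the running time and the depth of every $F_i$. Property (a) is a union bound over the phases.

Each edge of $T_i$ has both endpoints in one tree of $F_i$. Since $T_0=\emptyset$ and $F_i\subseteq T_{i-1}\cup A\cup H$, induction shows that the vertices of each tree of $F_i$ lie in one component of $A\cup H$. The case $i=r+1$ is (b).

For (c), fix a spanning forest of $A/\mathcal P_r$ before the last decomposition. It has fewer than $N_r$ edges. Every open cluster is left by an edge of this forest, and each edge leaves at most two clusters. The expected number of open clusters is thus at most $2\cdot\frac q{1000}\cdot\mathbb E[N_r]\le\mathrm{cc}(A)/100$. ∎

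### 3.2 The Labeling Algorithm

Call $x\in\mathbb F_2^V$ *even* if its entries sum to zero. The forests $F_i$ let us solve $\partial y=x$ inside $A\cup H$.

**Lemma 3.4.** *Suppose that the clustering algorithm outputs the single cluster $V$. Then there is a linear map $\mathsf{Route}$ from even vectors to $\mathbb F_2^{A\cup H}$ with $\partial\,\mathsf{Route}(x)=x$. It can be evaluated on $\ell$ vectors in $\widetilde O(D/p+\ell)$ rounds.*

*Proof.* Put $x_{r+1}=x$. For $i=r+1,\dots,1$, we maintain that $x_i$ sums to zero on every tree of $F_i$. This holds initially because $F_{r+1}$ is a spanning tree.

Let $y_i$ assign to each edge of $F_i$ the sum of $x_i$ over the subtree below it, so that $\partial y_i=x_i$. Write $y_i=y_i'\oplus y_i''$, where $y_i''$ is the restriction of $y_i$ to $T_{i-1}$. Then $y_i'$ is supported on $A\cup H$.

Set $x_{i-1}=\partial y_i''$. For $i>1$, each edge of $T_{i-1}$ has both endpoints in one tree of $F_{i-1}$, so the invariant is preserved. Also $x_0=0$, since $T_0=\emptyset$.

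Define $\mathsf{Route}(x)=\bigoplus_i y_i'$. This is linear in $x$, and
$$\partial\,\mathsf{Route}(x)=\bigoplus_i(x_i\oplus x_{i-1})=x.$$
Each level is one convergecast on $F_i$, and the $\ell$ instances are pipelined. ∎

**Sketches.** Fix an integer $s\geq1$. Encode the endpoints and weight of each edge $e$ as a nonzero element $\alpha_e$ of a field of characteristic two and size $\mathrm{poly}(n)$. For $Z\subseteq E$, define the $O(s)$-word string
$$\mathsf{Sketch}(Z)=\bigoplus_{e\in Z}(\alpha_e,\alpha_e^2,\dots,\alpha_e^{2s}).$$
Any $2s$ or fewer of these vectors are linearly independent, by the Vandermonde determinant. Hence distinct sets of at most $s$ edges have distinct sketches.

We can now state and prove the formal version of Theorem 1.5.

**Theorem 3.5.** *Let $A$ be connected. In $\widetilde O(D/p+s)$ rounds one can compute a set $H$, containing each edge with probability at most $p$, and labels for the edges of $J=A\cup H$. The label of $e$ consists of $\phi(e)$, of $O(1)$ words, and $\sigma(e)$, of $O(s)$ words. With probability at least $0.98$, both of the following hold.*

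- *(L1) A set $F\subseteq J$ of one or two edges is a cut of $J$ if and only if $\bigoplus_{e\in F}\phi(e)=0$.*
- *(L2) For every $X\subseteq V$, we have $\bigoplus_{e\in\delta_J(X)}\sigma(e)=\mathsf{Sketch}(\delta(X))$.*

*Proof.* Apply Theorem 3.1. Since $\mathrm{cc}(A)=1$, with probability at least $0.99$ there is no open cluster, and then $V$ is the only cluster. Assume this happens. We apply $\partial$ and $\mathsf{Route}$ to strings bit by bit.

Each edge of $J$ draws a uniform string $y(e)$ of $\Theta(\log n)$ bits. Set $\phi=y\oplus\mathsf{Route}(\partial y)$. In each bit position, the map $y\mapsto\phi$ is linear, takes values in the circulations of $J$, and fixes every such circulation. So the bit positions of $\phi$ are independent uniform circulations of $J$. The sum of $\phi$ over a cut of $J$ is zero, and its sum over any other nonempty subset of $J$ is uniform. A union bound gives (L1) w.h.p.

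Each vertex $v$ computes $x(v)=\mathsf{Sketch}(\delta(\{v\}))$. These strings sum to zero, so we may set $\sigma=\mathsf{Route}(x)$. By (1), the sum of $\sigma$ over $\delta_J(X)$ equals $\bigoplus_{v\in X}x(v)=\mathsf{Sketch}(\delta(X))$. ∎

## 4 A Subgraph that Crosses a Minimum Cut at Most Twice

Until Section 5.3, we assume that the vertices know numbers $k$ and $\Lambda$ such that $\lambda\le\Lambda<2\lambda$ and some minimum cut has at most $k$ edges. Fix such a cut $C^*$. Let $s=\lceil c\,k\log n\rceil$ for a large enough constant $c$.

**Definition 4.1 (Guides).** A connected subgraph $J$ is a *guide* if:

- (G1) $|J\cap C^*|\le 2$, and $J\setminus C^*$ has exactly two components;
- (G2) every $X\subseteq V$ with $|\delta_J(X)|\le 2$ satisfies $|\delta(X)|\le s$.

A guide remains a guide when edges outside $C^*$ are added to it.

**Theorem 4.2.** *In $\widetilde O(kD)$ rounds one can compute a subgraph that is a guide with probability at least $1/1000$.*

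Tree packing normally requires minimum spanning trees (MSTs), which are too slow to compute. We compute a part of each tree and let random edges connect the rest.

**Lemma 4.3.** *Let $G'$ be a connected multigraph on $V$ whose edges are copies of edges of $G$, totally ordered by one-word keys. In $\widetilde O(D/p)$ rounds one can compute a subset $K$ of the MST of $G'$, and a set $H$ containing each edge with probability at most $p$, such that $K\cup H$ is connected w.h.p.*

*Proof.* We run $R=\Theta(\log n)$ Borůvka phases, starting from $K=H=\emptyset$. In each phase, apply Theorem 3.1 to $A=K\cup H$ with parameter $p/R$, and add its random edges to $H$. Then each cluster other than $V$ adds to $K$ the least edge of $G'$ leaving it. This edge belongs to the MST by the cut rule. The bounds on the running time and on $H$ follow.

Let $A'$ be the new set $K\cup H$, and let $Y$ be the number of open clusters. By (b), each component of $A'$ is a union of clusters. If $A'$ is disconnected, then every cluster has selected an edge, so each component contains at least two clusters. A closed cluster contains a component of $A$. Thus every component of $A'$ contains an open cluster or two components of $A$, and
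$$\mathrm{cc}(A')\le Y+\mathrm{cc}(A)/2.$$
Let $\Phi$ be $\mathrm{cc}(A)$ if $A$ is disconnected, and $0$ otherwise. By (c), each phase multiplies $\mathbb E[\Phi]$ by at most $0.51$. So $\Phi=0$ at the end, w.h.p. ∎

**The construction.**

1. Replace each edge $e$ by $w(e)$ copies. Keep each copy independently with probability $\rho=\min\{1,c'\log n/\Lambda\}$, for a large constant $c'$. Call the result $G'$. The copies of an edge are maintained locally by its endpoints.
2. Let $t=\Theta(\log^2 n)$. For $i=1,\dots,t$, apply Lemma 4.3 with $p=1/(100tk)$ to obtain $K^i$ and $H^i$. The edges of $G'$ are ordered by their *load*, with ties broken by identifiers. The load of an edge is the number of earlier sets $K^j$ that contain it.
3. Choose $i\in\{1,\dots,t\}$ uniformly at random, and put $J_0=K^i\cup H^i$.
4. Obtain the output $J_1$ from $J_0$ by adding each edge $e\in E$ independently with probability $\min\{1,\frac{w(e)}{4\Lambda}+\frac1{4k}\}$.

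This takes $\widetilde O(kD)$ rounds.

**Analysis.**

**Claim 4.4.** *With probability at least $1/20$, the subgraph $J_0$ is connected and $|J_0\cap C^*|\le 2$.*

*Proof.* Let $G'$ have $m'\le\mathrm{poly}(n)$ edges and edge connectivity $\lambda'$. By Fact 2.2, w.h.p. $1\le\lambda'=O(\log n)$, and $G'$ has at most $1.25\lambda'$ copies of edges of $C^*$. Assume this, and choose the constant in $t$ so that $t\ge 100\lambda'\ln m'$.

Give an edge of load $\ell$ the length $1.1^{\ell}$, and let $U$ be the total length of $G'$. The MST has length at most $2U/\lambda'$ (Lemma A.2), and so does its subset $K^i$. Each iteration therefore multiplies $U$ by at most $1+0.2/\lambda'$. Initially $U=m'$, so each final load is at most
$$\frac{\ln m'+0.2\,t/\lambda'}{\ln 1.1}\le 10.5\ln m'+\frac{2.1\,t}{\lambda'}.$$
Summing over the copies of edges of $C^*$ gives
$$\sum_{i=1}^t|K^i\cap C^*|\le 13.2\,\lambda'\ln m'+2.625\,t\le 2.8\,t.$$
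Hence at least a $1/15$ fraction of the indices satisfy $|K^i\cap C^*|\le 2$. The probability that some $H^i$ meets $C^*$ is at most $tpk=1/100$. All the sets $K^i\cup H^i$ are connected w.h.p. Since $1/15-1/100>1/20$, the claim follows. ∎

*Proof of Theorem 4.2.* Condition on a subgraph $J_0$ as in Claim 4.4. Step 4 samples no edge of $C^*$ with probability at least $1-\frac{\lambda}{4\Lambda}-\frac14\ge\frac12$.

The graph $J_0\setminus C^*$ has two or three components, each contained in one side of $C^*$. If it has three, then one side is the union of two components $S_1,S_2$. The total weight of the edges of $G$ between them is
$$\tfrac12\big(w(\delta(S_1))+w(\delta(S_2))-\lambda\big)\ge\lambda/2>\Lambda/4.$$
Step 4 samples one of these edges with probability at least $1-e^{-1/16}\ge 1/17$, independently of its choices on $C^*$. In either case, $J_1$ satisfies (G1) with probability at least $1/34$.

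Since $J_0$ is connected, at most $n^4$ cuts of $G$ contain at most two edges of $J_0$. If such a cut has more than $s$ edges, then Step 4 samples at least $s/(4k)\ge\frac c4\log n$ of them in expectation. By the Chernoff bound and a union bound, w.h.p. it samples at least three edges from each such cut. This gives (G2).

The overall success probability is at least $\frac1{20}\cdot\frac1{34}$ minus an arbitrarily small inverse polynomial, which is at least $1/1000$. ∎

## 5 Finding a Minimum Cut from the Labels

In this section we prove the following.

**Theorem 5.1.** *Given a guide, one can find a minimum cut in $\widetilde O(kD)$ rounds with probability at least $1/2$.*

Apply Theorem 3.5 to the guide, with $p=1/(100k)$ and with $s$ as in Section 4. With probability at least $0.97$, the added edges miss $C^*$ and the labels satisfy (L1) and (L2). We assume this in Sections 5.1 and 5.2. The labeled subgraph $J$ is then a guide. By (G2) and (L2), whenever $|\delta_J(X)|\le 2$, the labels of $\delta_J(X)$ reveal all edges of $\delta(X)$ and their weights.

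### 5.1 Rings and Their Summaries

Call two non-bridge edges of $J$ equivalent if they are equal or together form a cut of $J$. Transitivity follows by taking the symmetric difference of two cuts. We call the equivalence classes *rings*; they are the cut classes of [PT11], together with singletons. By (L1), the bridges are the edges with $\phi(e)=0$, and two other edges share a ring exactly when their $\phi$ labels agree.

**Lemma 5.2.** *If a ring $Q$ has at least two edges, then $J\setminus Q$ has $|Q|$ components, called pieces. Contracting the pieces turns $Q$ into a cycle.*

For distinct edges $f,g$ of a ring, let $\mathrm{cut}(f,g)$ be the unique cut of $G$ that meets $J$ in $\{f,g\}$. Its sides are the two arcs of pieces between $f$ and $g$. Put $\mathrm{cut}(f,f)=\emptyset$. The set $\mathrm{cut}(f,g)$ has at most $s$ edges and can be decoded from $\sigma(f)\oplus\sigma(g)$. For edges $e,f,g$ of one ring, uniqueness gives
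$$\mathrm{cut}(f,g)=\mathrm{cut}(f,e)\oplus\mathrm{cut}(e,g).\tag{2}$$

If $J\cap C^*$ is a single edge, it is a bridge. Otherwise, by (G1), its two edges $f^*,g^*$ lie on a cycle of $J$. They then share a ring, and $C^*=\mathrm{cut}(f^*,g^*)$.

**Segments.** A *segment* is a sequence $I=(f_0,W_1,f_1,\dots,W_j,f_j)$ of consecutive edges and pieces of a ring, read in either direction, with $j\ge 0$ and distinct edges. Its *interior* is $W=W_1\cup\dots\cup W_j$. Two segments are *disjoint* if they share no edge. Disjoint segments of one ring have disjoint interiors, since each piece is incident to exactly two edges of the ring.

For $f=f_i$ we have $\mathrm{cut}(f_0,f)=\delta(W_1\cup\dots\cup W_i)$. We split this set in two:

- $\mathrm{in}(f)$ consists of its edges with both endpoints in $W$;
- the *trace* $\tau(f)=\mathrm{cut}(f_0,f)\cap\delta(W)$ consists of the others.

The traces form a chain $\tau(f_0)\subseteq\dots\subseteq\tau(f_j)=\delta(W)$. Also $|\delta(W)|\le s$, since $\delta(W)=\mathrm{cut}(f_0,f_j)$.

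**Summaries.** Let $B$ be a nonempty set of edges of $I$. The *summary* of $(I,B)$ consists of $\phi(f_0)$, $\sigma(f_0)$, $\sigma(f_j)$, and a table. The table has one row $(\tau,a,f)$ for each distinct trace $\tau$ of an edge of $B$. Here $f$ minimizes $w(\mathrm{in}(f))$ among the edges of $B$ with that trace, and $a=w(\mathrm{in}(f))$.

There are at most $s+1$ rows. Their traces can be stored as prefixes of a single ordering of $\delta(W)$. A summary therefore takes $O(s)$ words.

**Lemma 5.3.** *Let $I,I'$ be disjoint segments of one ring. From the summaries of $(I,B)$ and $(I',B')$ alone, one can compute:*

1. *(Reverse) the summary of $(I,B)$ with $I$ read in the opposite direction;*
2. *(Compare) the minimum of $w(\mathrm{cut}(f,f'))$ over $f\in B$ and $f'\in B'$, and a pair attaining it;*
3. *(Join) the summary of $(I'',B\cup B')$, if $I''$ is a segment that begins with $I$ and ends with $I'$.*

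*Proof.* We use primes for the objects associated with $I'$ and $I''$.

*Reverse.* Reversal exchanges $f_0$ and $f_j$, preserves $\mathrm{in}(f)$, and replaces $\tau(f)$ by $\delta(W)\setminus\tau(f)$.

*Compare.* Decode $Z_0=\mathrm{cut}(f_0,f_0')$. By (2),
$$\mathrm{cut}(f,f')=\mathrm{in}(f)\oplus\tau(f)\oplus Z_0\oplus\tau'(f')\oplus\mathrm{in}'(f').$$
Consider an edge with both endpoints in $W$. It is not in $\tau(f)$. It is not in $\tau'(f')$ or $\mathrm{in}'(f')$, because $W\cap W'=\emptyset$. It is not in $Z_0$ either: the subgraph of $J$ induced on $W$ is connected and contains neither $f_0$ nor $f_0'$, so $W$ lies on one side of $Z_0$.

Thus $\mathrm{in}(f)$ is disjoint from the other four sets. The same holds for $\mathrm{in}'(f')$, and so
$$w(\mathrm{cut}(f,f'))=w(\mathrm{in}(f))+w(\mathrm{in}'(f'))+w\big(\tau(f)\oplus Z_0\oplus\tau'(f')\big).$$
It suffices to minimize this expression over pairs of rows.

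*Join.* The labels of the two end edges of $I''$ are available, and they give $\delta(W'')$. For $f\in B$, put $Z=\tau(f)$. For $f\in B'$, put $Z=Z_0\oplus\tau'(f)$.

By (2) and the disjointness just shown, $\mathrm{cut}(f_0,f)$ is the disjoint union of $Z$ and the old set $\mathrm{in}(f)$ or $\mathrm{in}'(f)$. The edges of that old set have both endpoints in $W''$. So the new trace of $f$ is $Z\cap\delta(W'')$, and $w(\mathrm{in}''(f))$ is the old value plus $w(Z\setminus\delta(W''))$.

Within each of $B$ and $B'$, the set $Z$ depends only on the old trace. We may therefore transform the rows of both tables, and keep the best row for each new trace. ∎

### 5.2 The Decoding Algorithm

The algorithm maintains a set $L$ of *live* non-bridge edges, with the following invariant.

> Each live edge $e$ owns a segment $I(e)$ containing $e$, and a nonempty set $B(e)$ of edges of $I(e)$. The segments of different live edges are disjoint. The endpoints of $e$ know the summary of $(I(e),B(e))$ and the direction in which $I(e)$ traverses $e$.

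To *compare* two live edges of a ring, a vertex applies Lemma 5.3(2) and *records* the resulting pair and weight. Every recorded weight will be the weight of a cut of $G$.

**Step 1: Bridges.** Each bridge $e$ decodes its cut from $\sigma(e)$ and records the weight. Every other edge $e\in J$ becomes live, with $I(e)=(e)$ and $B(e)=\{e\}$.

**Step 2: Reducing the number of live edges.** We run $R=\Theta(\log n)$ phases. A phase first computes $M=|L|$ using $T$, and does nothing if $M\le 1$. Otherwise it applies Theorem 3.1 to $A=J\setminus L$ with $p=1/(10sR)$. This gives a set $H$ and a clustering $\mathcal P$, both used only in this phase. The vertices count the clusters, and proceed according to their number $N$.

*Case 1: $N\le 0.9M$.* Apply Fact 2.1 to $L/\mathcal P$ with $\beta=1/20$. Each group is spanned by a tree of depth $O(\log n)$, whose nodes are clusters and whose edges are live. The vertices of each cluster learn the summaries of all edges on its path to the root of that tree.

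Now consider each live edge $e$ that has both endpoints in one group and is not an edge of the group's tree. This includes live edges inside a cluster. The endpoints of $e$ exchange their lists, and compare $e$ with every listed edge that has the same $\phi$ label. Then $e$ leaves $L$. The invariant is unaffected.

*Case 2: $N>0.9M$.* Call a cluster $X$ *thin* if $\delta_J(X)$ consists of exactly two edges, both live, and no live edge has both endpoints in $X$. Every cluster tosses a fair coin. A thin cluster *acts* if it gets heads and the clusters at the other ends of its two edges get tails. Thus no live edge is incident to two acting clusters.

Let $X$ act, with $\delta_J(X)=\{e,e'\}$. These edges share a ring, and $X$ is an arc of pieces between them. The root of $X$ collects their summaries and compares them. It reverses the segments as necessary so that $I(e)$ enters $X$ through $e$ and $I(e')$ exits $X$ through $e'$.

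Let $I''$ be the segment that starts with $I(e)$, continues along the ring through $X$, and ends with $I(e')$. The root computes the summary of $(I'',B(e)\cup B(e'))$ and sends it to $e$, which now owns this pair. The edge $e'$ leaves $L$.

To check the invariant, consider a third live edge of the same ring. It is not inside $X$, and its segment contains neither $e$ nor $e'$. So its segment has no edge inside $X$. The only edges of $I''$ outside $I(e)$ and $I(e')$ are inside $X$, and clusters are vertex-disjoint. Hence all segments remain disjoint.

**Step 3: Output.** A convergecast on $T$ selects a record of least weight. Its one or two edges broadcast their $\sigma$ labels, and every vertex decodes the cut.

**Claim 5.4.** *The decoding algorithm takes $\widetilde O(kD)$ rounds.*

*Proof.* In each phase, the clustering takes $\widetilde O(sD)$ rounds and has depth $d=\widetilde O(sD)$. The decomposition in Case 1 takes $O(d\log n)$ rounds. The lists have $O(s\log n)$ words and pass through $O(\log n)$ levels of clusters, which takes $\widetilde O(d+s)$ rounds with pipelining. Case 2 and Step 3 take $O(d+s+D)$ rounds. Finally, $s=\widetilde O(k)$. ∎

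**Claim 5.5.** *W.h.p., at most one edge is live after Step 2.*

*Proof.* Consider a phase with $M\ge 2$. Condition on its clustering, and let $Y$ be the number of open clusters. We show that in both cases the expected number of edges leaving $L$ is at least $(0.23M-Y)/8$.

In Case 1, at least $0.95M$ live edges have both endpoints in one group, in expectation. At most $N\le 0.9M$ of them are tree edges. So at least $M/20$ edges leave in expectation, which exceeds the stated bound.

In Case 2 we have $N\ge 2$. For a closed cluster $X$, the set $\delta_J(X)$ is nonempty and consists of live edges. It has at least two edges, because no live edge is a bridge. Hence a closed cluster that is not thin contains at least three of the $2M$ endpoints of live edges, counted with multiplicity. The number of thin clusters is therefore at least
$$N-Y-2M/3\ge 0.23M-Y.$$
Each acts with probability at least $1/8$, which gives the bound.

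Since $J$ is connected, $\mathrm{cc}(J\setminus L)\le M+1$. Theorem 3.1(c) then gives $\mathbb E[Y]\le 0.02M$. So at least $M/40$ edges leave in expectation. Each phase thus multiplies the expectation of $M\cdot\mathbf 1[M\ge 2]$ by at most $39/40$, and the claim follows from Markov's inequality. ∎

**Claim 5.6.** *With probability at least $0.8$, the weight $\lambda$ is recorded.*

*Proof.* If $J\cap C^*$ is a bridge, this happens in Step 1. Otherwise $C^*=\mathrm{cut}(f^*,g^*)$. Say that $C^*$ is *represented* if $f^*\in B(e)$ and $g^*\in B(e')$ for two distinct live edges $e,e'$. This holds after Step 1. Comparing $e$ with $e'$ records the weight $\lambda$.

Call a phase *bad* if $C^*$ is represented by $e,e'$ at its start, and its set $H$ meets $\mathrm{cut}(e,e')$. That cut is fixed before $H$ is sampled, and it has at most $s$ edges. So the probability that some phase is bad is at most $Rsp=1/10$.

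Consider a phase that is not bad and starts with $C^*$ represented by $e,e'$. We show that it either compares $e$ with $e'$ or keeps $C^*$ represented.

In Case 2, the sets $B(\cdot)$ are merged in pairs and none is discarded. If $B(e)$ is merged with $B(e')$, the two edges are compared first.

In Case 1, there is nothing to prove unless one of the two edges, say $e$, leaves $L$. The set $(J\setminus L)\cup H$ avoids $\mathrm{cut}(e,e')$. By Theorem 3.1(b), every cluster lies on one side of this cut. The clusters at the two ends of $e$ lie on opposite sides, and belong to the same group. The path between them in the group's tree must cross the cut, using a live edge other than $e$. The only such edge is $e'$. So $e'$ is on the list of an endpoint of $e$, and the two edges are compared.

By Claim 5.5, w.h.p. $C^*$ is no longer represented at the end. If in addition no phase was bad, the weight $\lambda$ has been recorded. ∎

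Since $0.97\cdot 0.8>1/2$, Claims 5.4 and 5.6 prove Theorem 5.1.

### 5.3 The Minimum Cut Algorithm

*Proof of Theorem 1.4.* A *trial* runs the algorithm of Theorem 4.2, followed by that of Theorem 5.1. We run $\Theta(\log n)$ independent trials for each power of two $\Lambda\le 2w(E)$. Each trial is given its prescribed $\widetilde O(kD)$ rounds. It is dropped if it exceeds a time or size bound, or if some operation is undefined.

A trial with wrong parameters or unlucky random choices may return an incorrect list of at most $s$ edges, so we check every output. Let $S$ be the set of vertices whose path to the root of $T$ contains an odd number of listed edges. If $S=\emptyset$, we drop the trial. Otherwise $\delta(S)$ is a cut, since the root is not in $S$, and we compute its weight. This takes $O(D)$ rounds. If the list was a cut, it equals $\delta(S)$.

We return the lightest cut found, or the cut around the root if all trials were dropped.

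Suppose that some minimum cut has at most $k$ edges. One value of $\Lambda$ lies in $[\lambda,2\lambda)$, and each trial with that value finds a minimum cut with probability at least $1/2000$. So some trial succeeds w.h.p. There are $O(\log^2 n)$ trials, for a total of $\widetilde O(kD)$ rounds. ∎

*Proof of Theorem 1.3.* Apply Theorem 1.4 with $k=1,2,4,\dots$, and stop when the returned cut has weight at most $k$. This cannot happen while $k<\lambda$. Weights are positive integers, so a minimum cut has at most $\lambda$ edges. Hence, w.h.p., the first $k\ge\lambda$ returns a minimum cut and the algorithm stops. The running times form a geometric series with sum $\widetilde O(\lambda D)$. ∎

## A Missing Proofs

The statements in this appendix are standard. We prove them for completeness.

**Lemma A.1.** *A multigraph with $1\le P\le n$ nodes and at least $2P$ edges has a cycle of length at most $2r$, where $r=\lceil\log_2 n\rceil$.*

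*Proof.* We may assume that there are no loops or parallel edges. Repeatedly delete a node of degree at most two. Deleting all nodes would remove at most $2(P-1)$ edges, so a subgraph of minimum degree at least three remains. From any of its nodes there are at least $3\cdot 2^{r-1}>n$ non-backtracking walks of length $r$. Two of them end at the same node, and their union contains the required cycle. ∎

**Lemma A.2.** *In a multigraph with edge connectivity $\lambda'\ge 1$ and positive edge lengths of total $U$, an MST has length at most $2U/\lambda'$.*

*Proof.* Fix $\theta\ge 0$, and suppose that the edges of length at most $\theta$ form $j$ components. An MST has exactly $j-1$ edges longer than $\theta$. If $j\ge 2$, each component is left by at least $\lambda'$ edges, so the graph has at least $j\lambda'/2$ edges longer than $\theta$. Thus the MST contains at most a $2/\lambda'$ fraction of the edges longer than $\theta$. Integrating over $\theta$ proves the lemma. ∎

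*Proof of Lemma 5.2.* Take a cycle $Z$ of $J$ through an edge of $Q$. A cycle meets every cut in an even number of edges, and every two edges of $Q$ form a cut. So $Z$ contains all of $Q$, and $Z\setminus Q$ consists of $|Q|$ paths, some of which may be single vertices.

The two edges of $Q$ at the ends of such a path form a cut of $J$ that separates it from the rest of $Z$. Hence the paths lie in distinct components of $J\setminus Q$. Since $J$ is connected, every component of $J\setminus Q$ contains an endpoint of an edge of $Q$, and therefore one of these paths. The cyclic order of the paths on $Z$ gives the required cycle. ∎
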